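\documentclass{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\fol}{\textup{F{\o}l}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title[A characterization of F{\o}lner functions]{Relative isoperimetric inequalities and a characterization of F{\o}lner functions of groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an isoperimetric inequality which compares the F{\o}lner function of a group at two scales. It leads to a complete description, with no regularity assumption, of the F{\o}lner functions of amenable groups of exponential growth: a non-decreasing function $f$ occurs, up to asymptotic equivalence, if and only if $e^nf(n)$ is equivalent to $f(n)$. In particular, we determine all F{\o}lner functions of elementary amenable groups. A group whose F{\o}lner function is doubling at one large scale is shown to be virtually nilpotent. For residually-$p$ groups, we reduce Grigorchuk's Gap Conjecture on F{\o}lner functions to torsion groups. Finally, we construct a simple random walk which is diffusive along a subsequence but not cautious, answering a question of Erschler and Zheng.
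\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an amenable group with a finite symmetric generating set $S$. We write $|g|$ for the word length, $B(n)$ for the ball of radius $n$, and
\[
\lambda_{G,S}=\lim_{n\to\infty}\#B(n)^{1/n}
\]
for the growth rate. The boundary $\partial V$ of a finite set $V\subset G$ consists of those $x\in V$ for which $xs\notin V$ for some $s\in S$. For $n\in\N=\{1,2,\dots\}$, the \emph{F{\o}lner function} $\fol_{G,S}(n)$ is the least cardinality of a non-empty finite set $V$ with $\#\partial V\le\#V/n$.

For non-decreasing functions on $\N$ we write $f_1\preceq f_2$ if there are $C,K\in\N$ with $f_1(n)\le Cf_2(Kn)$ for all $n$. We write $f_1\simeq f_2$, and call the functions equivalent, if also $f_2\preceq f_1$. The equivalence class $\fol_G$ of the F{\o}lner function is independent of $S$.

Which functions are F{\o}lner functions of groups? The basic restriction is the inequality of Coulhon and Saloff-Coste \cite{CSC}. It says that $\#B(n)\preceq\fol_G(n)$, so that $\fol_G(n)\succeq e^n$ when $G$ has exponential growth. Our first result says that an exponential factor is gained anew at every scale, however large the F{\o}lner function has already become.

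\begin{thm}\label{thm:ineq}
For every amenable group $G$, every finite symmetric generating set $S$ and every $n\in\N$,
\[
\fol_{G,S}(32n)\ \ge\ \tfrac14\,\lambda_{G,S}^{8n}\ \fol_{G,S}(n).
\]
\end{thm}

For groups of exponential growth there is no other restriction. This is the main result of the paper.

\begin{thm}\label{thm:main}
For a non-decreasing function $f:\N\to[1,\infty)$ the following are equivalent.
\begin{enumerate}
\item[(i)] $f\simeq\fol_G$ for some finitely generated amenable group $G$ of exponential growth.
\item[(ii)] $e^nf(n)\simeq f(n)$.
\item[(iii)] $f(n)\simeq\exp(n+\tau(n))$ for some non-decreasing $\tau:\N\to[0,\infty)$.
\end{enumerate}
The group in \textup{(i)} can be chosen to be $3$-generated, residually finite and (locally finite)-by-$\Z$.
\end{thm}

A finitely generated elementary amenable group is virtually nilpotent or has exponential growth \cite{Chou}. A virtually nilpotent group of growth degree $d$ has F{\o}lner function equivalent to $n^d$. Hence we obtain:

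\begin{cor}
Up to equivalence, the F{\o}lner functions of finitely generated elementary amenable groups are exactly the functions $n^d$, $d=0,1,2,\dots$, and the functions $\exp(n+\tau(n))$ with $\tau\ge0$ non-decreasing.
\end{cor}

The argument behind Theorem \ref{thm:ineq}, combined with the structure theory of approximate groups \cite{BGT}, also restricts F{\o}lner functions in intermediate growth.

\begin{thm}\label{thm:doubling}
For every $K\ge1$ there is $n_0$ with the following property. If a finitely generated amenable group satisfies $\fol_{G,S}(32n)\le K\,\fol_{G,S}(n)$ for one value $n\ge n_0$, then it is virtually nilpotent.
\end{thm}

\begin{exa}\label{exa:plateau}
Put $n_1=2$ and $n_{i+1}=n_i^3$. Let $f(n)$ be the largest of the numbers $e^n$ and $\exp(n_i^2)$, $n_i\le n$. Then $e^n\le f(n)\le e^{n^2}$, and $f$ is constant on each interval $[n_i,n_i^2]$. This function is not equivalent to the F{\o}lner function of any group. Indeed, an equivalence with constants $C,K$ would give $\fol_{G,S}(32Kn_i)\le C^2\fol_{G,S}(Kn_i)$ for large $i$, so $G$ would be virtually nilpotent. By contrast, $e^nf(n)$ is equivalent to a F{\o}lner function.
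\end{exa}

\subsection{Earlier work on prescribed F{\o}lner functions}
Erschler computed F{\o}lner functions of wreath products \cite{Er03} and constructed groups of intermediate growth with arbitrarily large F{\o}lner functions \cite{Er06}. Gromov \cite[Section 8.2]{Gro} indicated that functions with sufficiently fast growing derivatives are realized by elementary amenable groups. Brieussel and Zheng \cite{BZ} realized the functions $\exp(g(n))$ for which $g(n)/n$ is non-decreasing.

Our starting point is the paper of Erschler and Zheng \cite{EZ}. Given a non-decreasing, polynomially bounded $\tau$, they construct a nilpotent-by-cyclic group whose F{\o}lner function agrees with $\exp(n+\tau(n))$ up to constant factors in the argument and in the exponent. They point out that for irregular $\tau$ such estimates do not determine the equivalence class. Theorem \ref{thm:main} realizes the class exactly and for every $\tau$. It also shows that these functions account for all groups of exponential growth. Example \ref{exa:plateau} shows that a bounded factor in the exponent can decide whether a function occurs.

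The proof of Theorem \ref{thm:ineq} borrows two devices from additive combinatorics. One is the selection of popular differences, as in the Balog--Szemer\'edi--Gowers theorem. The other is a counting argument in the manner of Ruzsa, close to that of Tao \cite[Proposition 4.5]{Tao}. The groups in Theorem \ref{thm:main} are diagonal products of wreath products with expander lamps, an idea due to Brieussel and Zheng \cite{BZ}. The factors are finite, as in \cite{EZ}. The new point is a spectral gap for a whole finite layer at once, which avoids any loss in the exponent.

\subsection{The Gap Conjecture}
Grigorchuk \cite{Gri} conjectured that every F{\o}lner function is polynomial or at least exponential. We do not settle this conjecture, and the description of F{\o}lner functions in intermediate growth remains open. See \cite{Gri26} for a recent discussion of the companion conjecture on volume growth.

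For residually-$p$ groups which are not virtually nilpotent, the growth bound of \cite{Gri89} gives $\fol_G(n)\succeq e^{\sqrt n}$. The exponential bound was proved in \cite{EZ} for the Grigorchuk groups. We show that in this class only torsion groups can cause the conjecture to fail.

\begin{thm}\label{thm:gap}
Let $G$ be a finitely generated amenable residually-$p$ group which is not virtually nilpotent. Then $\fol_G(n)\succeq e^n$, or $G$ maps onto an infinite residually-$p$ torsion group.
\end{thm}

In particular, the conjecture holds for just-infinite residually-$p$ groups with an element of infinite order. The F{\o}lner function of a group dominates those of its quotients, so the conjecture for all residually-$p$ groups would follow from the torsion case.

\subsection{Diffusive and cautious random walks}
As in \cite{EZ}, a random walk $(W_n)$ is \emph{diffusive along a subsequence} if $\liminf_n\E|W_n|/\sqrt n<\infty$. It is \emph{cautious} if
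\[
\limsup_n\ \mathbb P\Big(\max_{k\le n}|W_k|\le c\sqrt n\Big)>0\qquad\text{for every }c>0.
\]
By a theorem of Erschler and Ozawa \cite{EO}, a group with a cautious simple random walk has Shalom's property $H_{\rm FD}$. Whether the two conditions are equivalent was left open in \cite{EZ}. They are not.

\begin{thm}\label{thm:cautious}
There is a finitely generated elementary amenable group with a simple random walk $(W_n)$ such that
\[
\liminf_n\frac{\E|W_n|}{\sqrt n}<\infty\qquad\text{and}\qquad\lim_n\ \mathbb P\big(|W_n|\le\tfrac12\sqrt n\big)=0.
\]
\end{thm}

We do not know whether the diffusive bound can hold for all $n$ in such an example, or whether cautious walks are always diffusive along a subsequence.

\section{Proofs of the isoperimetric inequalities}

We drop $G$ and $S$ from the notation. By following a geodesic word for $b$ up to the first exit from $V$, one sees that
\begin{equation}\label{eq:exit}
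\#\{x\in V:\ xb\notin V\}\le|b|\,\#\partial V .
\end{equation}

The intersection of a F{\o}lner set with a typical left translate of itself is again a F{\o}lner set, and so it cannot be small. The next lemma records the consequence for the shape of the original set.

\begin{lem}\label{lem:popular}
Let $V$ be a non-empty finite set with $\#\partial V\le\#V/(32n)$ and $\#V\le K\,\fol(n)$. Then there are sets $H\subset G$ and $V_0\subset V$ with
\[
\#H\le K\,\#V,\qquad\#V_0\ge\tfrac34\#V,
\]
such that for every $y\in V_0$ at least $\frac34\#V$ elements $x\in V$ satisfy $yx^{-1}\in H$.
\end{lem}

\begin{proof}
For $g\in G$ put $V_g=V\cap gV$. Then $\#V_g$ is the number of pairs $(y,x)\in V\times V$ with $yx^{-1}=g$, so $\sum_g\#V_g=(\#V)^2$. Since $\partial(gV)=g\,\partial V$, we have
\[
\partial V_g\subset(\partial V\cap gV)\cup(V\cap g\,\partial V).
\]
Summing over $g$ gives
\[
\sum_g\#\partial V_g\le2\,\#\partial V\,\#V\le\frac{(\#V)^2}{16n}.
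\]
Let $H$ be the set of $g$ for which $V_g\ne\emptyset$ and $\#\partial V_g\le\#V_g/n$. For $g\in H$ we have $\#V_g\ge\fol(n)$. Therefore $\#H\le(\#V)^2/\fol(n)\le K\#V$.

The number of pairs $(y,x)$ with $yx^{-1}\notin H$ is
\[
\sum_{g\notin H}\#V_g\le n\sum_g\#\partial V_g\le\tfrac1{16}(\#V)^2 .
\]
Hence at most $\frac14\#V$ elements $y$ are the first entry of more than $\frac14\#V$ such pairs. Let $V_0$ consist of the other elements of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Let $V$ realize $\fol(32n)$, and apply Lemma \ref{lem:popular} with $K=\fol(32n)/\fol(n)$. Fix $y_0\in V_0$ and $m\in\N$. For each $w\in B(8nm)$ fix a factorization $w=b_1\cdots b_m$ with $|b_i|\le8n$.

Given $w$, choose $x_1,\dots,x_m\in V$ one after another so that
\[
h_i:=y_{i-1}x_i^{-1}\in H\qquad\text{and}\qquad y_i:=x_ib_i\in V_0 .
\]
At step $i$ an element $x\in V$ can be excluded for three reasons:
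\[
y_{i-1}x^{-1}\notin H,\qquad xb_i\notin V,\qquad xb_i\in V\setminus V_0 .
\]
By Lemma \ref{lem:popular} and \eqref{eq:exit}, each reason excludes at most $\frac14\#V$ elements. So there are at least $(\frac14\#V)^m$ admissible sequences $(x_i)$ for each $w$.

We claim that the tuple $(h_1,\dots,h_m,y_m)\in H^m\times V$ determines $w$ and $(x_i)$. Since $x_i^{-1}y_i=b_i$, we have
\[
h_1\cdots h_m\,y_m=y_0\,w .
\]
This determines $w$, and with it $b_1,\dots,b_m$. Then $x_i=h_i^{-1}y_{i-1}$ and $y_i=x_ib_i$ are recovered by induction. It follows that
\[
\#B(8nm)\,\big(\tfrac14\#V\big)^m\le(K\#V)^m\,\#V .
\]
Taking $m$-th roots and letting $m\to\infty$, we get $\lambda^{8n}\le4K$.
\end{proof}

\begin{cor}\label{cor:absorb}
If $G$ has exponential growth, then $e^n\,\fol(n)\simeq\fol(n)$.
\end{cor}

\begin{proof}
Choose $k\in\N$ with $\lambda^{8k}\ge4e$. Then $\fol(32kn)\ge\frac14\lambda^{8kn}\fol(kn)\ge e^n\fol(n)$.
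\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
We use the following theorem of Breuillard, Green and Tao \cite[Corollary 11.2]{BGT}. For each $K'$ there is $r$ such that a finitely generated group is virtually nilpotent whenever it contains a finite set $A\supset B(r)$ with $\#(A^2)\le K'\#A$. We find $A$ as in \cite[Proposition 4.5]{Tao}.

Let $V$ realize $\fol(32n)$, and let $H,V_0$ be as in Lemma \ref{lem:popular}. For $y,y'\in V_0$, at least $\frac12\#V$ elements $x\in V$ satisfy both $yx^{-1}\in H$ and $y'x^{-1}\in H$. Thus $yy'^{-1}$ has at least $\frac12\#V$ representations as $hh'^{-1}$ with $h,h'\in H$. Writing $M=\#V_0$ and $L=3K^2$, we obtain
\[
\#(V_0V_0^{-1})\le2K^2\#V\le LM .
\]

Put $r(b)=\#\{x\in V_0:xb\in V_0\}$ and $A=\{b:r(b)\ge M/(2L)\}$. If $|b|\le8n$, then $r(b)\ge\frac14\#V$ by \eqref{eq:exit}. So $A\supset B(8n)$.

We have $\sum_br(b)=M^2$. The sum $\sum_br(b)^2$ counts the solutions in $V_0$ of $x^{-1}y=x'^{-1}y'$, that is, of $x'x^{-1}=y'y^{-1}$. By the Cauchy--Schwarz inequality it is at least $M^4/\#(V_0V_0^{-1})\ge M^3/L$. The terms with $b\notin A$ contribute at most $M^3/(2L)$, and $r(b)\le M$. Hence $\#A\ge M/(2L)$.

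For each $w\in A^2$ fix a factorization $w=b_1b_2$ with $b_i\in A$. Choose $x_i\in V_0$ with $y_i=x_ib_i\in V_0$. The triple $(x_1,\,y_1x_2^{-1},\,y_2)$ determines $w$, $x_1$ and $x_2$. Therefore $\#(A^2)\,(M/2L)^2\le LM^3$, and $\#(A^2)\le8L^4\#A$. The quoted theorem applies once $n$ is large in terms of $K$.
\end{proof}

\begin{rem}
The formula of \cite{Er03} for the F{\o}lner function of a wreath product is proved under a hypothesis on the base group: for every $C$ there is $k$ such that $\fol(kn)>C\,\fol(n)$ for all $n$. By Theorem \ref{thm:doubling} and the known asymptotics for virtually nilpotent groups, every infinite finitely generated amenable group satisfies it.
\end{rem}

We end the section with an inequality needed for Theorem \ref{thm:gap}. It is a version, for chains of subgroups, of the inequalities for direct sums in \cite[Section 6.1]{Gro} and \cite[Corollary 1.2]{EZ}.

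\begin{lem}\label{lem:chain}
Let $g_1,\dots,g_k\in B(r)$, and suppose that $g_i\notin\langle g_1,\dots,g_{i-1}\rangle$ for all $i$. Then $\fol(2r)\ge2^{k/2}$.
\end{lem}

\begin{proof}
We show by induction on $k\ge0$ that every non-empty finite set $V$ satisfies
\begin{equation}\label{eq:edges}
\sum_{i=1}^k\#\{x\in V:xg_i\in V\}\le\#V\log_2\#V .
\end{equation}
The case $k=0$ is trivial. Split $V$ into its non-empty intersections $V_c$ with the left cosets of $\langle g_1,\dots,g_{k-1}\rangle$. By induction, the terms with $i<k$ add up to at most $\sum_c\#V_c\log_2\#V_c$. Right multiplication by $g_k$ is injective and moves each point out of its coset. So the points of $V_c$ contribute to the last term at most
\[
\min\{\#V_c,\ \#V-\#V_c\}\le\#V_c\log_2(\#V/\#V_c).
\]
This proves \eqref{eq:edges}. If $\#\partial V\le\#V/(2r)$, then by \eqref{eq:exit} each term on the left of \eqref{eq:edges} is at least $\frac12\#V$.
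\end{proof}

\section{Groups with prescribed F{\o}lner function}

For a finite group $E$ acting unitarily on a Hilbert space, $P_E$ denotes the orthogonal projection onto the $E$-invariant vectors.

\subsection{The lamp groups}
In $\PSL_2(\Z)$ consider
\[
\alpha=\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\beta=\sigma\alpha\sigma^{-1}.
\]
The subgroup $\Theta=\langle\alpha\rangle*\langle\beta\rangle\cong\Z/3*\Z/3$ has index two. For each prime $p\ge5$ it maps onto the simple group $\PSL_2(\F_p)$, and we keep the letters $\alpha,\beta$ for the images. Conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ is an automorphism $\iota$ of $\PSL_2(\F_p)$ of order two which inverts both $\alpha$ and $\beta$. Let $\Theta_p$ be the image of $\Theta$ in $\PSL_2(\F_p)\times\Theta/[\Theta,\Theta]$.

\begin{lem}\label{lem:angle}
There is $\theta<1$ such that $\|P_{\langle\alpha\rangle}P_{\langle\beta\rangle}\|\le\theta$ for every prime $p\ge5$ and every unitary representation of $\Theta_p$ without non-zero invariant vectors.
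\end{lem}

\begin{proof}
The image of $\Theta$ in $\PSL_2(\F_2)\times\PSL_2(\F_3)\cong\mathrm{Sym}(3)\times\Alt(4)$ is $\Alt(3)\times\Alt(4)$, which maps onto $(\Z/3)^2$. So the abelianization map of $\Theta$ factors through reduction modulo $6$. Hence $\Theta\to\Theta_p$ factors through reduction modulo $6p$.

By Selberg's theorem, the congruence quotients of $\PSL_2(\Z)$ have a uniform spectral gap, and so do those of $\Theta$; see \cite[Chapter 4]{Lub}. Thus there is $\kappa>0$, independent of $p$, such that every unit vector $v$ in the representation is moved at least $\kappa$ by $\alpha$ or by $\beta$. If $\|P_{\langle\alpha\rangle}P_{\langle\beta\rangle}v\|$ were close to $1$, then $v$ would be close to both $P_{\langle\beta\rangle}v$ and $P_{\langle\alpha\rangle}P_{\langle\beta\rangle}v$. It would then be almost fixed by $\alpha$ and $\beta$.
\end{proof}

\subsection{The construction}
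Fix primes $p_j\ge5$ for $j\ge1$. Put $m_j=4^j$, $\Gamma_j=\PSL_2(\F_{p_j})$ and
\[
N_j=\{\varphi:\Z\to\Gamma_j\ \mid\ \varphi(x+m_j)=\iota(\varphi(x))\text{ for all }x\}\ \cong\ \Gamma_j^{\,m_j}.
\]
The simple factors of $N_j$ are indexed by the residues modulo $m_j$. Let $\Z=\langle t\rangle$ act on each $N_j$ by $(t\varphi t^{-1})(x)=\varphi(x-1)$.

Define $a,b\in\prod_jN_j$ as follows. The $j$-th component of $a$ takes the value $\alpha$ at $0$ and is supported on $m_j\Z$. The $j$-th component of $b$ takes the value $\beta$ at $m_j/2$ and is supported on $m_j/2+m_j\Z$. Let
\[
G=\langle a,b,t\rangle\le\Big(\prod_jN_j\Big)\rtimes\Z,\qquad S=\{a^{\pm1},b^{\pm1},t^{\pm1}\}.
\]
Write $a_x=t^xat^{-x}$ and $b_x=t^xbt^{-x}$. The definitions give three facts.
\begin{enumerate}
\item[(a)] The $a_x$ have order $3$ and commute with each other. The same holds for the $b_x$.
\item[(b)] The $j$-th component of $[a_x,b_y]$ is non-trivial exactly when $x-y\equiv m_j/2\pmod{m_j}$. For given $x,y$ this happens for at most one $j$.
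\item[(c)] The $j$-th components of $a_x$ and $a_{x+m_j}$ are inverse to each other. The same holds for $b$.
\end{enumerate}

By (b), the commutator $[a_{m_j/2},b_0]$ is a non-trivial element of one simple factor of $N_j$. Its conjugates under $\langle a_{m_j/2},b_0\rangle$ generate this factor, and $t$ permutes the factors transitively. Hence $N_j\subset G$.

The $3^n$ products $\prod_{0\le x<n}a_x^{e_x}$ are distinct and have length at most $3n$, so $G$ has exponential growth. It is residually finite, because $t$ acts on each $N_j$ with finite order.

\begin{lem}\label{lem:upper}
The group $G$ is (locally finite)-by-$\Z$, and
\[
\fol(n)\le2n\cdot81^n\prod_{j:\ m_j<4n}\#N_j .
\]
\end{lem}

\begin{proof}
Let $U=\langle a_x,b_x:0\le x<2n\rangle$. By (a) and (b), its commutator subgroup lies in $\prod_{m_j<4n}N_j$ and its abelianization has order at most $9^{2n}$. Every finitely generated subgroup of the kernel of $G\to\Z$ is conjugate into such a group $U$. This gives the first claim.

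The set $V=\{ut^x:u\in U,\ 0\le x<2n\}$ is invariant under right multiplication by $a$ and $b$. Its boundary consists of the points with $x=0$ or $x=2n-1$, so $\#\partial V=\#V/n$.
\end{proof}

\subsection{The lower bound and proof of Theorem \ref{thm:main}}
A single passage of the lamplighter operates all simple factors of $N_j$ at once. For this reason the spectral gap of one lamp passes to the whole layer.

\begin{lem}\label{lem:lower}
There is an absolute constant $C_0\in\N$ such that for all $J\ge1$
\[
\fol(C_0m_J)\ge\tfrac12\prod_{j\le J}\#N_j .
\]
\end{lem}

\begin{proof}
Fix $j$ and write $m=m_j$. For $0\le x<m$ put
\[
\tilde a_x=a_x^{-1}a_{x+m},\qquad\tilde b_x=b_x^{-1}b_{x+m}.
\]
We describe the components of these elements in $N_i$.
\begin{itemize}
\item For $i<j$ they are trivial, by (c), since $2m_i$ divides $m$.
\item For $i=j$ they equal those of $a_x$ and $b_x$, by (a) and (c).
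\item For $i>j$ they all commute, by (a) and (b), since $2m\le m_i/2$.
\end{itemize}

Let $x'\in[0,m)$ be the residue of $x-m/2$, and put $E_x=\langle\tilde a_x,\tilde b_{x'}\rangle$. The $j$-th components of the elements of $E_x$ are supported on $x+m\Z$. Hence the groups $E_0,\dots,E_{m-1}$ commute with each other. For a suitable sign, $\alpha\mapsto\tilde a_x$, $\beta\mapsto\tilde b_{x'}^{\pm1}$ defines an epimorphism $\Theta_{p_j}\to E_x$. It maps the commutator subgroup onto the simple factor of $N_j$ indexed by $x$. So the finite group $E=E_0\cdots E_{m-1}$ contains $N_j$.

Let $\mathcal A$ be the group generated by all $\tilde a_x$, and $\mathcal B$ the group generated by all $\tilde b_x$. In the right regular representation $\rho$ of $G$ we have
\[
P_{\mathcal A}P_{\mathcal B}=\prod_{x=0}^{m-1}P_{\langle\tilde a_x\rangle}P_{\langle\tilde b_{x'}\rangle}.
\]
Decompose $\ell^2(G)$ into the joint eigenspaces of the commuting projections $P_{E_x}$. These subspaces are $E$-invariant. On a subspace where some $P_{E_x}$ vanishes, the corresponding factor has norm at most $\theta$ by Lemma \ref{lem:angle}, and the other factors have norm at most $1$. Thus $P_{\mathcal A}P_{\mathcal B}$ has norm at most $\theta$ on the kernel of $P_E$. It follows that for every $f\in\ell^2(G)$
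\begin{equation}\label{eq:gap}
(1-\theta)\|f-P_Ef\|\le\|f-P_{\mathcal A}P_{\mathcal B}f\|\le\|f-P_{\mathcal A}f\|+\|f-P_{\mathcal B}f\| .
\end{equation}

Now let $\#\partial V\le\varepsilon\#V$, and let $f=\mathbf 1_V/\sqrt{\#V}$. By \eqref{eq:exit}, $\|\rho(g)f-f\|^2\le2|g|\varepsilon$. Every element of $\mathcal A$ has the form $\prod_{0\le x<2m}a_x^{e_x}$, so it has length at most $6m$. The same bound holds in $\mathcal B$. Averaging over these groups, we see that each term on the right of \eqref{eq:gap} is at most $\sqrt{12m\varepsilon}$. As $N_j\subset E$,
\[
\|f-P_{N_j}f\|^2\le\|f-P_Ef\|^2\le\frac{48\,m_j\,\varepsilon}{(1-\theta)^2}.
\]

Let $N=\prod_{j\le J}N_j$. The projections $P_{N_j}$ commute and their product is $P_N$. Therefore
\[
\|f-P_Nf\|^2\le\sum_{j\le J}\|f-P_{N_j}f\|^2\le\frac{64\,m_J\,\varepsilon}{(1-\theta)^2}.
\]
Take $C_0\ge128/(1-\theta)^2$ and $\varepsilon=1/(C_0m_J)$. Then
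\[
\frac12\le\langle P_Nf,f\rangle=\frac1{\#N}\sum_{g\in N}\frac{\#(V\cap Vg)}{\#V}\le\frac{\#V}{\#N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (ii) depends only on the equivalence class of $f$, so (i) implies (ii) by Corollary \ref{cor:absorb}. To pass from (ii) to (iii), take $\tau=\log f$.

Assume (iii). Put $m_0=1$ and $\tau_j=\tau(m_j)-\tau(m_{j-1})\ge0$. Let $p_j\ge5$ be the least prime for which $\#\Gamma_j\ge\exp(\tau_j/m_j)$. Since $\#\PSL_2(\F_p)=(p^3-p)/2$, Bertrand's postulate gives $\#\Gamma_j\le60\exp(\tau_j/m_j)$. Hence
\[
\tau(m_J)-\tau(1)\le\sum_{j\le J}\log\#N_j\le\tau(m_J)+6m_J .
\]
Let $G$ be the group constructed above from these primes. By Lemma \ref{lem:upper}, for some constant $C$,
\[
\fol(n)\le\exp(Cn+\tau(4n))\preceq\exp(n+\tau(n)).
\]
Given $n$, apply Lemma \ref{lem:lower} with $n\le m_J\le4n$. This gives $\fol(4C_0n)\ge\frac12e^{\tau(n)-\tau(1)}$. Since $G$ has exponential growth, Corollary \ref{cor:absorb} yields
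\[
\exp(n+\tau(n))\preceq e^n\,\fol(n)\simeq\fol(n).
\]
So $\fol_G\simeq f$. The remaining properties of $G$ were checked above.
\end{proof}

\begin{rem}
The quotient $G/\bigoplus_jN_j$ is the lamplighter group over $\Z$ with lamps $(\Z/3)^2$, and the elements of $\bigoplus_jN_j$ have finite conjugacy classes. By the results of Shalom and Gournay used in \cite[Section 4.4]{EZ}, the group $G$ has property $H_{\rm FD}$. Thus every F{\o}lner function of a group of exponential growth is attained by a group with this property.
\end{rem}

\section{Residually-$p$ groups}

In this section subgroups of pro-$p$ groups are closed, and generation in pro-$p$ groups is topological. We use the following facts from \cite[Chapters 3, 4 and 7]{DDMS}. A finitely generated pro-$p$ group $N$ with $[N,N]\subset N^{p^2}$ is powerful, and hence has finite rank. Pro-$p$ groups of finite rank are finitely presented and linear over $\Z_p$, and their class is closed under extensions.

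The next lemma follows a familiar pattern from the theory of powerful groups.

\begin{lem}\label{lem:powerful}
Let $P$ be a pro-$p$ group, let $a\in P$, and let $q$ be a power of $p$. Let $N$ be the normal closure of $a^{pq}$ and $\Phi(N)$ its Frattini subgroup. If $\dim_{\F_p}N/\Phi(N)\le q$, then $N$ has finite rank.
\end{lem}

\begin{proof}
Put $N_2=\Phi(N)$ and $N_3=N_2^p[N_2,N]$. The element $a$ acts unipotently on $N/N_2$, so $a^q$ acts trivially there. Hence $a^q$ acts on $N/N_3$ by $x\mapsto xz(x)$, where $z$ is a homomorphism into the central elementary abelian subgroup $N_2/N_3$. Such a homomorphism vanishes on $N_2/N_3$. Therefore $a^{pq}$ acts trivially on $N/N_3$. So do its conjugates, and thus $N/N_3$ is abelian.

Let $M=N/N^{p^2}$, and let $M'$ be its commutator subgroup. In $M/(M')^p[M',M]$, all commutators and $p$-th powers are central of order dividing $p$. So the image of $N_3$ in this quotient is trivial. Since $[N,N]\subset N_3$, we get $M'=(M')^p[M',M]$, which in a pro-$p$ group forces $M'=1$. Hence $[N,N]\subset N^{p^2}$. Finally, $N$ is finitely generated by assumption.
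\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\widehat G$ be the pro-$p$ completion of $G$. If it has finite rank, then $G$ is linear. By the Tits alternative and the Milnor--Wolf theorem, $G$ then has exponential growth, and $\fol_G(n)\succeq e^n$.

Otherwise, choose a normal subgroup $R$ of $\widehat G$ which is maximal subject to $P=\widehat G/R$ having infinite rank. To see that Zorn's lemma applies, let $R_\infty$ be the closure of the union of a chain of such subgroups. If $\widehat G/R_\infty$ had finite rank, it would be finitely presented, so $R_\infty/R_\infty^p[R_\infty,\widehat G]$ would be finite. Some member of the chain would map onto this quotient and would therefore equal $R_\infty$, a contradiction.

All proper quotients of $P$ have finite rank. Hence no non-trivial normal subgroup of $P$ has finite rank. The image of $G$ in $P$ is infinite and residually-$p$. If it is a torsion group, we are done. So let $a\in G$ have infinite order in $P$.

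Let $q$ be a power of $p$, and let $N$ be the normal closure of $a^{pq}$ in $P$. By Lemma \ref{lem:powerful}, $N/\Phi(N)$ has dimension greater than $q$. Let $X_\ell\subset N/\Phi(N)$ be the span of the conjugates of $a^{pq}$ by elements of $B(\ell)$. If $X_\ell=X_{\ell+1}$, then this finite subspace is invariant under $G$, hence under $P$, and it equals $N/\Phi(N)$. It follows that $\dim X_q\ge q$.

We can therefore choose $q$ conjugates of $a^{pq}$ in $G$, of length at most $(p|a|+2)q$, whose images in $N/\Phi(N)$ are linearly independent. By Lemma \ref{lem:chain},
\[
\fol\big(2(p|a|+2)q\big)\ge2^{q/2}.
\]
This holds for all powers $q$ of $p$, so $\fol_G(n)\succeq e^n$.
\end{proof}

\section{A diffusive random walk which is not cautious}

The example is a diagonal product of virtually abelian groups of growing dimension. The large dimension prevents the walk from staying unusually close to the identity. The generators are chosen so that, on typical vectors, the word metric is Euclidean up to a constant independent of the dimension.

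\subsection{The factors}
Let $m\ge16$ be a power of $2$, and let $X\subset\R^m$ be the hyperplane of vectors with sum zero. The group $\Alt(m)$ acts irreducibly on $X$. By \cite{Mil}, it is generated by an element $\alpha$ of order $2$ and an element $\beta$ of order $3$. We write $\|v\|_2$ for the Euclidean norm and put $\|v\|_4=(\frac1m\sum_iv_i^4)^{1/4}$.

Let $\phi\in X$ be a vector with coordinates $\pm\lceil(m/2i)^{1/4}\rceil$, $1\le i\le m/2$. Then $\|\phi\|_2^2\le8m$. Two coordinates of $\phi$ coincide, so its orbit under $\Alt(m)$ contains all its rearrangements, including $-\phi$. Let $\|\cdot\|$ be the norm on $X$ whose unit ball is the convex hull of this orbit. We claim that
\begin{equation}\label{eq:major}
\|v\|\le2\|v\|_4\qquad(v\in X).
\end{equation}
By H\"older's inequality, the sum of the $k$ largest coordinates of $v$ is at most
\[
\min\{k,m-k\}^{3/4}m^{1/4}\|v\|_4 .
\]
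For $\phi$ this sum is at least $\min\{k,m-k\}^{3/4}(m/2)^{1/4}$. By Rado's theorem \cite{Rado}, a vector majorized by $\phi$ is a convex combination of rearrangements of $\phi$. This proves \eqref{eq:major}.

Let $\Delta_m$ be the group of affine isometries of $X^{\Z/m}$ generated by three maps. The map $t$ is given by $(tv)_x=v_{x-1}+\phi$. The map $a$ applies $\alpha$ to $v_0$, and the map $b$ applies $\beta$ to $v_{m/2}$. The linear parts form a finite group, and the translation parts are integral.

The conjugate $a_x=t^xat^{-x}$ changes only the block $x$, and $b_y=t^ybt^{-y}$ changes only the block $y+m/2$. Let $\mathcal L=\langle a,b,t\rangle$ be the lamplighter group over $\Z$ with lamps $\Z/2\times\Z/3$. It follows that a word of length less than $m/2$ which is trivial in $\mathcal L$ is trivial in $\Delta_m$.

Given powers of two $16\le m_1<m_2<\cdots$, let $G_J$ be the subgroup of $\mathcal L\times\prod_{j\le J}\Delta_{m_j}$ generated by the diagonal elements $a,b,t$. Define $G$ in the same way using all $j$. In each group we use the generating set $S=\{a,b^{\pm1},t^{\pm1}\}$. The kernel of $G\to\mathcal L$ lies in $\bigoplus_j\Delta_{m_j}$, so $G$ is elementary amenable.

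For $g\in G_J$, let $c_{j,x}(g)$ be the block $x$ of the image of the origin under $g$ in the $j$-th factor. Put $\|c(g)\|=\max_{j\le J,\,x}\|c_{j,x}(g)\|$, and let $\bar g$ be the image of $g$ in $\mathcal L$.

\begin{lem}\label{lem:length}
There is a constant $C_J$ such that $|g|\le2|\bar g|+\|c(g)\|+C_J$ for all $g\in G_J$.
\end{lem}

\begin{proof}
The function $\|c(\cdot)\|$ is subadditive and is at most $1$ on $S$. Let $R$ be the kernel of $G_J\to\mathcal L$. Let $T\subset R$ be the finite index subgroup of elements which act as translations in all factors. Any $g$ can be brought into $T$ by multiplying it by a word of length $|\bar g|$ and by one of finitely many coset representatives. So it suffices to prove that $|g|\le\|c(g)\|+O_J(1)$ for $g\in T$.

The element $[a_{m_j/2},b_0]\in R$ acts non-trivially on a single block of the $j$-th factor, with linear part $[\alpha,\beta]$, and trivially elsewhere. The groups $\Alt(m_j)$ are simple. Taking products of conjugates, we see that every $\gamma\in\prod_{j\le J}\Alt(m_j)^{m_j}$ is the linear part of some $h_\gamma\in R$.

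Let $\xi=c(t)$ be the vector which has $\phi$ in every block. The unit ball of the maximum norm is the convex hull of the vectors $\gamma\xi$. Given $\gamma$, choose $\gamma'$ with $\gamma'\xi=-\gamma\xi$. If $k\ge0$ is a multiple of $m_J$, then
\[
h_\gamma t^kh_\gamma^{-1}\cdot h_{\gamma'}t^{-k}h_{\gamma'}^{-1}
\]
belongs to $T$, translates by $2k\gamma\xi$, and has length at most $2k+O_J(1)$.

For $g\in T$, write $c(g)=\sum_\gamma s_\gamma\,\gamma\xi$ with $s_\gamma\ge0$ and $\sum s_\gamma=\|c(g)\|$. Round each $s_\gamma$ down to a multiple of $2m_J$. We obtain an element of $T$ of length at most $\|c(g)\|+O_J(1)$, which differs from $g$ by a translation of bounded norm. There are finitely many such translations in $T$, since they are integral.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cautious}}
Let $(W_n)$ be the simple random walk for $S$. Fix a factor $\Delta_m$ and a block $x$. A step $a$ or $b^{\pm1}$ does not change $c_x(W_n)$. A step $t^{\pm1}$ changes it by $\pm\gamma\phi$, where $\gamma\in\Alt(m)$ is determined by the linear part of $W_n$. Thus $c_x(W_n)$ is a martingale with bounded increments.

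The linear part performs an irreducible random walk on a finite group containing $\Alt(m)^m$. By the ergodic theorem, the averages of the conditional covariances converge to an $\Alt(m)$-invariant form on $X$ of trace $\frac25\|\phi\|_2^2$. By irreducibility this form is $s_m^2\,\mathrm{Id}_X$, where
\[
s_m^2=\frac{2\|\phi\|_2^2}{5(m-1)}\le4 .
\]
By the martingale central limit theorem, $c_x(W_n)/\sqrt n$ converges in law to a centered Gaussian vector $Z_m$ in $X$ with this covariance. The second moments are bounded, so expectations of Lipschitz functions converge as well.

\emph{The walk is not cautious.} For $g\in G$ we have $\|c_{j,0}(g)\|_2\le\|\phi\|_2\,|g|$. Hence, with $m=m_j$,
\[
\limsup_n\mathbb P\big(|W_n|\le\tfrac12\sqrt n\big)\le\mathbb P\big(\|Z_m\|_2^2\le\tfrac14\|\phi\|_2^2\big)=\mathbb P\big(\chi^2_{m-1}\le\tfrac58(m-1)\big).
\]
The right side tends to $0$ as $j\to\infty$. This proves the second assertion of the theorem, for any choice of $(m_j)$.

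\emph{The walk is diffusive along a subsequence.} We have $\E\|Z_m\|_4\le2\cdot3^{1/4}<\frac83$. Moreover, $\|Z_m\|_4$ is a $2m^{-1/4}$-Lipschitz function of a standard Gaussian vector. Gaussian concentration gives
\[
\mathbb P\big(\|Z_m\|_4>3+u\big)\le\exp\big(-(u+\tfrac13)^2\sqrt m/8\big),\qquad u\ge0 .
\]
So the sum $D=\sum_mm\,\E(\|Z_m\|_4-3)_+$, taken over all powers of two $m\ge16$, is finite. By \eqref{eq:major}, in $G_J$ we have
\[
\frac{\|c(W_n)\|}{\sqrt n}\le6+2\sum_{j\le J}\sum_x\Big(\frac{\|c_{j,x}(W_n)\|_4}{\sqrt n}-3\Big)_+ .
\]
Therefore $\limsup_n\E\|c(W_n)\|/\sqrt n\le6+2D$.

In $\mathcal L$, the length of $\bar W_n$ is at most a constant times the range of the projected walk on $\Z$. So $\E|\bar W_n|=O(\sqrt n)$. Lemma \ref{lem:length} now provides a constant $C$, independent of $J$ and of $m_1,\dots,m_J$, such that $\E|W_n|\le C\sqrt n$ in $G_J$ for all sufficiently large $n$.

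We choose the sequence $(m_j)$ inductively. Given $m_1,\dots,m_J$, pick $n_J\ge J$ for which this bound holds in $G_J$. Then pick a power of two $m_{J+1}>\max\{m_J,4n_J\}$. A word of length at most $2n_J$ is trivial in $G$ exactly when it is trivial in $G_J$. So $W_{n_J}$ has the same length in the two groups, and $\E|W_{n_J}|\le C\sqrt{n_J}$ in $G$ for every $J$. \qed

\end{document}
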